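# Davis's theorem for noncommutative martingales, and transference without identical distribution

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Junge and Parcet [JP] removed the singularity at $p=1$ from the noncommutative Rosenthal inequality for identically distributed variables. Their Problems 1 and 2 ask whether identical distribution is needed. Classically, the singularity is absent for a much more general reason, Davis's theorem [Da]: every martingale satisfies
$$\mathbb E\sup_k|x_k|\approx \mathbb E\Big(\sum_k|dx_k|^2\Big)^{1/2}\approx\max_{\pm}\mathbb E\Big|\sum_k\pm dx_k\Big|.$$
We prove this theorem for noncommutative martingales and deduce scalar transference for arbitrary independent variables.

### Notation

Let $(\mathcal M,\tau)$ be a semifinite von Neumann algebra, with a filtration $(\mathcal M_k)_{k\ge1}$ and trace-preserving conditional expectations $E_k$. For a martingale $x=(x_k)_{k\le n}$, put $x_0=0$ and $dx_k=x_k-x_{k-1}$. Set $E_0=0$. The $\varepsilon_k$ are independent random signs. Constants in $\lesssim$ and $\approx$ are absolute.

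Write $S(x)^2=\sum_k|dx_k|^2$ and $s(x)^2=\sum_{k\ge2}E_{k-1}|dx_k|^2$. For $1\le p\le2$, the Hardy norms are
$$\|x\|_{\mathcal H_p}=\inf_{x=y+z}\|S(y)\|_p+\|S(z^*)\|_p,$$
$$\|x\|_{h_p}=\inf_{x=w+y+z}\Big(\sum_k\|dw_k\|_p^p\Big)^{1/p}+\|s(y)\|_p+\|s(z^*)\|_p .$$
All summands are martingales. In $h_p$ we take $y,z$ in $L_p\cap L_2$ with $y_1=z_1=0$. This is equivalent to the usual definition, because initial values and approximation errors can be put in the diagonal part $w$.

There are two standard ways to measure a noncommutative maximal function. The Pisier–Junge norm is
$$\|x\|_{L_p(\ell_\infty)}=\inf\{\|a\|_{2p}\|b\|_{2p}: x_k=au_kb,\ \|u_k\|\le1\}.$$
The other uses the distribution function from weak type inequalities (see [Cu, HJP, CR]):
$$\lambda_x(t)=\inf\{\tau(1-e): e\text{ a projection},\ \sup_k\|ex_ke\|\le t\},$$
$$\|x\|_{\Lambda_p}^p=\int_0^\infty pt^{p-1}\lambda_x(t)\,dt .$$
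In a commutative algebra both quantities equal $\|\sup_k|x_k|\|_p$.

### Previously known results

For $1<p\le2$, all these norms are equivalent to $\|x_n\|_p$, by Pisier–Xu [PX], Junge [Ju] and Junge–Xu [JX1]. The constants blow up as $p\to1$. At the endpoint, the following was known.

* One has $\max_\pm\|\sum\pm dx_k\|_1\lesssim\|x\|_{\mathcal H_1}$ [PX]. In the converse direction there are weak type estimates and the bound $\|x\|_{h_p}\lesssim(p-1)^{-1}\|x_n\|_p$ (Randrianantoanina [Ra]).
* One has $\mathcal H_1=h_1$ (Junge–Mei [JM], Perrin [Pe]).
* The inequality $\|x\|_{L_1(\ell_\infty)}\lesssim\|x\|_{\mathcal H_1}$ is false [JX2]. The reverse inequality was left open; the question is recorded in [Pe].
* Hong, Junge and Parcet [HJP] bounded asymmetric maximal functions by Hardy norms. At $p=1$ their estimates are of weak type or use modified Hardy spaces.
* For independent variables, the endpoint Rosenthal inequality was known classically [JS], in tracial versions without amalgamation [JSZ], and with amalgamation for free variables or identical copies (see [JP]).

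### New results

**Theorem A (Davis's theorem).** For $1\le p\le2$, every finite $L_p$ martingale satisfies
$$\|x\|_{\Lambda_p}\approx\|x\|_{\mathcal H_p}\approx\|x\|_{h_p}\approx\mathbb E\Big\|\sum_k\varepsilon_kdx_k\Big\|_p\approx\max_\pm\Big\|\sum_k\pm dx_k\Big\|_p .$$

The main new assertions are that the maximal quasi-norm and the randomized norm each dominate the Hardy norm.

**Corollary.**

1. One has $\|x\|_{\mathcal H_1}\lesssim\|x\|_{L_1(\ell_\infty)}$.
2. An infinite $L_1$ martingale converges in $\mathcal H_1$ if and only if $\|x\|_{\Lambda_1}<\infty$, if and only if $\sum dx_k$ converges unconditionally in $L_1$.
3. If a sequence is a martingale for two filtrations, its two $\mathcal H_1$ norms are equivalent with absolute constants.

The obstacle is that the projections defining $\lambda_x$ may depend on the future. We overcome it with a deterministic theorem. For self-adjoint $\tau$-measurable operators $x_1,\dots,x_n$ and $t>0$, Cuculescu's projections [Cu] are
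$$q_0=1,\qquad q_k=q_{k-1}-1_{(t,\infty)}(|q_{k-1}x_kq_{k-1}|).$$
They decrease, satisfy $\|q_kx_kq_k\|\le t$, and $q_k=q_k(t)$ belongs to the algebra generated by $x_1,\dots,x_k$.

**Theorem B (Cuculescu's projections are optimal on average).** For every such sequence and every $0<p<2$,
$$\sum_{l\in\mathbb Z}2^{lp}\,\tau\big(1-q_n(2^l)\big)\le C_p\|x\|_{\Lambda_p}^p .$$
The constant $C_p$ is bounded on compact subsets of $(0,2)$.

For the transference theorem, let $(\mathcal A,\varphi)$ be a von Neumann algebra with a normal faithful state. Let $\mathcal N\subset\mathcal A_k\subset\mathcal A$ be subalgebras invariant under the modular group, and let $E$ be the expectation onto $\mathcal N$.

The $\mathcal A_k$ are *increasingly independent* if $E(ab)=E(a)E(b)$ for $b\in\mathcal A_k$ and $a\in\langle\mathcal A_i:i<k\rangle$. They are *independent* if this holds for $a\in\langle\mathcal A_i:i\ne k\rangle$.

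Take a second such system $(\mathcal A'_k)$ over $\mathcal N$, with state-preserving isomorphisms $\pi_k:\mathcal A_k\to\mathcal A_k'$ fixing $\mathcal N$. For example, $\mathcal A'$ can be the amalgamated free product of the $\mathcal A_k$.

**Theorem C (transference).** Let $1\le p\le2$ and let $x_k\in L_p(\mathcal A_k)$ be arbitrary. If both systems are increasingly independent, then
$$\mathbb E\Big\|\sum_{k\le n}\varepsilon_kx_k\Big\|_p\approx\mathbb E\Big\|\sum_{k\le n}\varepsilon_k\pi_k(x_k)\Big\|_p .$$
If both are independent, the signs may be omitted.

This solves the scalar part of Problem 1 of [JP]. Formula (10) below gives Rosenthal's inequality with no singularity, as asked in Problem 2. The mixed-norm versions of these problems are not treated here.

The literature is cited from memory, and the claims of novelty are to the best of my knowledge. The determinant argument in Section 3 is inspired by volume estimates for greedy algorithms [DPW] and by log-determinant potentials in online learning. Section 5 combines Theorem B with Davis's removal of large jumps and Randrianantoanina's triangular decompositions [Ra].

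## 2. Preliminaries

Put $\nu_a(t)=\tau(1_{(t,\infty)}(|a|))$. We use the standard facts [FK]
$$\nu_a=\nu_{a^*},\qquad \nu_{a+b}(s+t)\le\nu_a(s)+\nu_b(t),\qquad \tau\Big(1-\bigwedge e_i\Big)\le\sum\tau(1-e_i).$$
For a projection $e$, they give
$$\nu_a(t)\le\tau(1-e)+t^{-2}\|ae\|_2^2,\qquad \|eae\|\le t\ \Rightarrow\ \nu_a(t)\le2\tau(1-e).\tag{1}$$
They also give $\lambda_{x+y}(s+t)\le\lambda_x(s)+\lambda_y(t)$, so $\Lambda_p$ is a quasi-norm. Taking adjoints, real parts or imaginary parts does not increase it. Moreover,
$$2^{-1/p}\|x_n\|_p\le\|x\|_{\Lambda_p}\le2^{1/p}\|x\|_{L_p(\ell_\infty)}.\tag{2}$$
The first inequality follows from (1). For the second, write $x_k=au_kb$ with $\|a\|_{2p}=\|b\|_{2p}$ and use $e=1_{[0,t]}(aa^*)\wedge1_{[0,t]}(b^*b)$.

We freely replace integrals of distribution functions by dyadic sums. Apart from Haagerup's reduction in Section 7, the substantial results we cite are these.

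**(K)** [LP; see also PX] For $1\le p\le2$ and $a_k\in L_p$,
$$\mathbb E\Big\|\sum\varepsilon_ka_k\Big\|_p\approx\inf_{a_k=b_k+c_k}\Big\|\Big(\sum|b_k|^2\Big)^{1/2}\Big\|_p+\Big\|\Big(\sum|c_k^*|^2\Big)^{1/2}\Big\|_p .$$

**(D)** [Ju] For $3/2\le p\le2$, martingales satisfy $\|x\|_{L_p(\ell_\infty)}\lesssim\|x_n\|_p$. The Banach spaces $L_p(\ell_\infty)$, $p\ge1$, form a complex interpolation scale [JX3].

**(R)** [JX1] One has $\|x\|_{\mathcal H_p}\lesssim\|x\|_{h_p}$ for $1\le p\le2$, and $\|x\|_{h_p}\approx\|x_n\|_p$ for $3/2\le p\le2$.

**Triangular decomposition.** Let $(f_j)_{j\in\mathbb Z}$ be increasing projections with $\tau(1-f_j)\to0$ as $j\to+\infty$. Suppose $v=v^*$ and $\|f_jvf_j\|\le K2^j$ for all $j$. Put
$$H_j(v)=\tfrac12(f_j+f_{j-1})\,v\,(f_j-f_{j-1}).$$
Since $H_j(v)+H_j(v)^*=f_jvf_j-f_{j-1}vf_{j-1}$, we have
$$\|H_j(v)\|\le K2^j,\qquad v=\lim_{J\to\infty}\sum_{|j|\le J}\big(H_j(v)+H_j(v)^*\big).\tag{3}$$
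The limit holds in measure. If $v\in L_p$ with $1\le p<\infty$, it also holds in $L_p$, because $f_j$ converges strongly at both ends. Recall that operator norm bounds pass to limits in measure.

## 3. Proof of Theorem B

**Lemma 1.** Let $h$ be self-adjoint and measurable, and let $P=1_{(1,\infty)}(|h|)$. If a projection $f$ satisfies $\|fhf\|\le\frac12$, then
$$\tau(P)\le8\,\tau\big(P(1-f)P\big).$$

*Proof.* Let $r=1_{[3/4,1]}(PfP)\le P$. Then $P-r\le4P(1-f)P$.

Let $w=rwr$ be the inverse of $PfP$ on the range of $r$, so that $r\le w\le\frac43r$. Put $v=fw$. Then
$$Pv=r,\qquad v^*v=w\le\tfrac43,\qquad v^*(1-P)v=w-r\le\tfrac13 .$$
Since $P$ commutes with $h$,
$$rhr=v^*(fhf)v-v^*(1-P)h(1-P)v.$$
Thus $\|rhr\|\le\frac43\cdot\frac12+\frac13=1$. By (1) in the algebra $P\mathcal MP$,
$$\tau(P)=\nu_{hP}(1)\le2\tau(P-r)\le8\tau(P(1-f)P).\qquad\square$$

**Lemma 2.** Let $b\ge0$ be measurable with $\tau\log(1+b)<\infty$. For every projection $P$,
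$$\tau\log(1+P^\perp bP^\perp)+\tau\Big(P\frac b{1+b}P\Big)\le\tau\log(1+b).$$

*Proof.* First suppose $b$ is bounded, hence integrable. Put $c=b^{1/2}Pb^{1/2}\le b$. The operators $P^\perp bP^\perp$ and $b-c=b^{1/2}P^\perp b^{1/2}$ have the same distribution function, and
$$\tau\log(1+b)-\tau\log(1+b-c)=\int_0^1\tau\big((1+b-\theta c)^{-1}c\big)\,d\theta\ge\tau\big((1+b)^{-1}c\big).$$
This is the assertion. In general, apply it to $\min(b,N)$ and use Fatou's lemma for convergence in measure [FK]. $\square$

**Lemma 3.** Let $t>0$. Suppose $a\ge0$ is measurable and every projection $f$ with $\|faf\|\le1$ satisfies $\max_k\|fx_kf\|\le t/2$. Then
$$\tau(1-q_n(t))\le16\,\tau\log(1+a).$$

*Proof.* Assume the right side is finite, and put $\Psi_k=\tau\log(1+q_kaq_k)$. Fix $k$. In the algebra $q_{k-1}\mathcal Mq_{k-1}$, set
$$h=t^{-1}q_{k-1}x_kq_{k-1},\quad b=q_{k-1}aq_{k-1},\quad f=1_{[0,1]}(b),\quad P=q_{k-1}-q_k.$$
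The hypothesis gives $\|fhf\|\le\frac12$. Also $q_{k-1}-f\le2b/(1+b)$. Lemmas 1 and 2 therefore give
$$\tau(q_{k-1}-q_k)\le16\,\tau\Big(P\frac b{1+b}P\Big)\le16(\Psi_{k-1}-\Psi_k).$$
Sum over $k$. $\square$

*Proof of Theorem B.* Assume $\|x\|_{\Lambda_p}<\infty$ and fix $\eta>0$. Choose projections $f'_i$ nearly attaining $\lambda_x(2^i)$, and put $f_j=\bigwedge_{i\ge j}f'_i$. These increase with $j$, and we can arrange that
$$\max_k\|f_jx_kf_j\|\le2^j,\qquad\sum_j2^{jp}\tau(1-f_j)\le C_p\|x\|^p_{\Lambda_p}+\eta .$$
Define
$$\Delta_j=f_j-f_{j-1},\qquad\gamma_i=16\cdot2^i(1+|i|)^2,\qquad a_l=\sum_j\gamma_{j-l}^2\Delta_j .$$
Each $a_l$ is measurable. If $\|fa_lf\|\le1$, then $\|\Delta_jf\|\le\gamma_{j-l}^{-1}$. By (3),
$$\|fx_kf\|\le2\sum_j2^j\gamma_{j-l}^{-1}=\frac{2^l}8\sum_{i\in\mathbb Z}(1+|i|)^{-2}\le\frac{2^l}2 .$$
Hence Lemma 3 applies with $t=2^l$ and $a=a_l$. It gives
$$\sum_l2^{lp}\tau(1-q_n(2^l))\le16\Big(\sum_i2^{-ip}\log(1+\gamma_i^2)\Big)\sum_j2^{jp}\tau(\Delta_j).$$
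The series in parentheses converges at $+\infty$ because $p>0$, and at $-\infty$ because $p<2$. The convergence is locally uniform in $p$. Use $\tau(\Delta_j)\le\tau(1-f_{j-1})$ and let $\eta\to0$. $\square$

An *array* is a family of projections $e_{j,k}$, for $j\in\mathbb Z$ and $0\le k\le n$, that increases in $j$, decreases in $k$, and satisfies $e_{j,0}=1$ and $e_{j,k}\in\mathcal M_k$ for $k\ge1$. Write
$$t_j(e)=\tau(1-e_{j,n}),\qquad|e|_p^p=\sum_j2^{jp}t_j(e),\qquad T_j(e)=\sum_{i\le j}4^it_i(e).$$
Summing a geometric series gives
$$\sum_j2^{j(p-2)}T_j(e)\le4|e|_p^p\qquad(1\le p\le3/2).\tag{4}$$

**Lemma 4.** Let $1/2\le p\le3/2$, and let $(v_k)_{k\le n}$ be adapted and self-adjoint. There is an array $e$ with
$$\|e_{j,k}v_ke_{j,k}\|\le2^j,\qquad |e|_p\lesssim\|v\|_{\Lambda_p}.$$

*Proof.* Take $e_{j,k}=\bigwedge_{l\ge j}q_k(2^l)$ and apply Theorem B. $\square$

## 4. The Hardy norm controls the maximal function

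We prove
$$\|x\|_{\Lambda_p}\lesssim\|x\|_{h_p}\qquad(1\le p\le3/2).\tag{5}$$
By the quasi-triangle inequality and taking adjoints, it suffices to treat the diagonal and column parts.

**Diagonal part.** Consider the map
$$(b_k)\mapsto\Big(\sum_{i\le k}(E_i-E_{i-1})b_i\Big)_k$$
from $\ell_p^n(L_p)$ to $L_p(\ell_\infty)$. Its norm is at most $2$ for $p=1$, by the triangle inequality. It is bounded for $p=2$, by orthogonality and (D). Interpolation and (2) give $\|w\|_{\Lambda_p}\lesssim(\sum\|dw_k\|_p^p)^{1/p}$.

**Column part.** Let $y$ be an $L_2$ martingale with $y_1=0$ and $s(y)\in L_p$. Put $s_k^2=\sum_{2\le i\le k}E_{i-1}|dy_i|^2$ and $s_{n+1}=s_n=s(y)$.

The sequence $v_k=s_{k+1}^2$ is adapted and satisfies $0\le v_k\le s_n^2$, so $\lambda_v\le\nu_{s_n^2}$. Apply Lemma 4 with exponent $p/2$ and keep the even levels. This gives an array with
$$\|e_{j,k}s_{k+1}^2e_{j,k}\|\le4^j,\qquad|e|_p\lesssim\|s(y)\|_p .$$
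For the martingale $y^j_k=\sum_{i\le k}dy_i\,e_{j,i-1}$, summation by parts gives
$$\|y_n^j\|_2^2=\sum_k\tau\big(s_k^2(e_{j,k-1}-e_{j,k})\big)+\tau(s_n^2e_{j,n}).$$
The sum is at most $4^jt_j(e)$. Since $s_n$ vanishes on $\bigwedge_ie_{i,n}$, the last term equals
$$\sum_{i\le j}\tau\big(s_n^2(e_{i,n}-e_{i-1,n})\big)\le\sum_{i\le j}4^it_{i-1}(e).$$
Thus $\|y_n^j\|_2^2\le5T_j(e)$.

Now $y_ke_{j,n}=y_k^je_{j,n}$. By (2) and (D) in $L_2$,
$$\lambda_y(2^j)\le t_j(e)+\lambda_{y^j}(2^j)\lesssim t_j(e)+4^{-j}T_j(e).$$
By (4), $\|y\|_{\Lambda_p}\lesssim\|s(y)\|_p$. This proves (5).

## 5. The maximal function controls the Hardy norm

We prove
$$\|x\|_{h_p}\lesssim\|x\|_{\Lambda_p}\qquad(1\le p\le3/2).\tag{6}$$
We may assume $x$ is self-adjoint and $\|x\|_{\Lambda_p}=1$. Let $e$ be its array from Lemma 4. Then $|e|_p\lesssim1$ and $\|e_{j,k}dx_ke_{j,k}\|\le2^{j+1}$.

### Step 1. Removing the large jumps

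Let $c_{j,k}=H_j(dx_k)$, formed with the projections $(e_{j,k})_j$. Then $\|c_{j,k}\|\le2^{j+1}$ and $c_{j,k}e_{j-1,k}=0$. Define
$$b_k=\sum_jc_{j,k}\,e_{j-1,k-1}=\sum_jc_{j,k}(e_{j-1,k-1}-e_{j-1,k}).$$
Put $\delta_{j,k}=\tau(e_{j-1,k-1}-e_{j-1,k})$, and let $b$ be the partial sum over a finite set $F$ of indices. The terms with $j\le l$ have total norm at most $2^{l+2}$. The $j$-th term has right support of trace at most $\delta_{j,k}$. Hence
$$\nu_b(2^{l+2})\le\sum_{j\in F,\ j>l}\delta_{j,k},\qquad\text{so}\qquad\|b\|_p^p\lesssim\sum_{j\in F}2^{jp}\delta_{j,k}.$$
Since $\sum_k\delta_{j,k}=t_{j-1}(e)$, the series defining $b_k$ converges in $L_p(\mathcal M_k)$, and $\sum_k\|b_k\|_p^p\lesssim1$.

Define self-adjoint martingales $z$ and $y$ by
$$dz_k=(b_k+b_k^*)-E_{k-1}(b_k+b_k^*),\qquad y=x-z.$$
Then $\|z\|_{h_p}\lesssim1$. Also $dy_k=u_k-E_{k-1}u_k$, where
$$u_k=dx_k-b_k-b_k^*=\sum_j\Big(c_{j,k}(1-e_{j-1,k-1})+(1-e_{j-1,k-1})c_{j,k}^*\Big).$$
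In particular, $y_1=u_1=0$. Compression by $e_{l,k-1}$ kills every term with $j>l$, so $\|e_{l,k-1}u_ke_{l,k-1}\|\le2^{l+3}$. This projection belongs to $\mathcal M_{k-1}$, and therefore
$$\|e_{l,k-1}dy_ke_{l,k-1}\|\le2^{l+4}.\tag{7}$$

### Step 2. An energy estimate

By (5), $\|z\|_{\Lambda_p}\lesssim1$. Let $e'$ be the array of $z$ from Lemma 4, and put $g_{j,k}=e_{j,k}\wedge e'_{j,k}$. Then $g$ is an array with $|g|_p\lesssim1$. From $y_k=x_{k-1}-z_{k-1}+dy_k$ and (7),
$$\|g_{j,k-1}y_kg_{j,k-1}\|\le18\cdot2^j.\tag{8}$$
These compressions lie in $L_p\cap\mathcal M\subset L_2$. We claim that
$$A_j:=\sum_k\|g_{j,k-1}dy_kg_{j,k-1}\|_2^2\lesssim T_j(g).\tag{9}$$

For projections $Q\le P$ and bounded $v=PvP\in L_2$,
$$\|v\|_2^2-\|QvQ\|_2^2=\|(P-Q)v\|_2^2+\|Qv(P-Q)\|_2^2\le2\|v\|^2\tau(P-Q).\tag{$*$}$$
Martingale orthogonality, followed by rearrangement of the sum, gives
$$A_j=\|g_{j,n}y_ng_{j,n}\|_2^2+\sum_k\Big(\|g_{j,k-1}y_kg_{j,k-1}\|_2^2-\|g_{j,k}y_kg_{j,k}\|_2^2\Big).$$
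By $(*)$ and (8), the sum is $\lesssim4^jt_j(g)$.

For the first term, note that $\|g_{i,n}y_ng_{i,n}\|_2^2\le(18\cdot2^i)^{2-p}\|y_n\|_p^p\to0$ as $i\to-\infty$. Telescoping in $i$ and using $(*)$ gives
$$\|g_{j,n}y_ng_{j,n}\|_2^2\lesssim\sum_{i\le j}4^it_{i-1}(g).$$
This proves (9).

### Step 3. Rows and columns

Fix $J$ and put $a_k=\sum_{|j|\le J}H_j(dy_k)$, now formed with the predictable projections $(g_{j,k-1})_j$. The $a_k$ are martingale differences in $L_p\cap\mathcal M$, and $a_1=0$.

The operator $a_kg_{l,k-1}$ is obtained from $g_{l,k-1}dy_kg_{l,k-1}$ by multiplying its matrix blocks by $0$, $\frac12$ or $1$. The blocks are orthogonal in $L_2$, so
$$\sum_k\|a_kg_{l,k-1}\|_2^2\le A_l.$$
Let $\sigma^2=\sum_kE_{k-1}|a_k|^2$. Since $g_{l,n}\le g_{l,k-1}$,
$$\|\sigma g_{l,n}\|_2^2\le\sum_k\tau\big(g_{l,k-1}E_{k-1}|a_k|^2\big)\le A_l .$$
By (1), $\nu_\sigma(2^l)\le t_l(g)+4^{-l}A_l$. Now (9) and (4) give $\|\sigma\|_p\lesssim1$, uniformly in $J$.

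Use $(a_k)$ as the column part of $y$ and $(a_k^*)$ as its row part. Then
$$\|y\|_{h_p}\le2\|\sigma\|_p+\Big(\sum_k\|dy_k-a_k-a_k^*\|_p^p\Big)^{1/p}.$$
The last term tends to zero as $J\to\infty$, by (3). Thus $\|y\|_{h_p}\lesssim1$, which proves (6).

## 6. Proof of Theorem A and the Corollary

We now have $\|x\|_{h_p}\approx\|x\|_{\Lambda_p}$ for $1\le p\le3/2$. For $3/2\le p\le2$, it follows from (2), (D) and (R).

The $h_p$ norm is invariant under changes of sign of the differences. Hence (2) gives
$$U:=\mathbb E\Big\|\sum\varepsilon_kdx_k\Big\|_p\le\max_\pm\Big\|\sum\pm dx_k\Big\|_p\lesssim\|x\|_{h_p}.$$
Also $U\lesssim\|x\|_{\mathcal H_p}\lesssim\|x\|_{h_p}$, by (K) and (R). It remains to prove $\|x\|_{h_p}\lesssim U$. We use the fact that $\Lambda_p$ does not depend on the filtration.

Let $\mathcal F_k$ be the algebra generated by $\varepsilon_1,\dots,\varepsilon_k$, and consider
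$$X_k=\sum_{i\le k}\varepsilon_i\otimes dx_i\in L_p(\mathcal F_n\otimes\mathcal M).$$

First view $(0,X_1,\dots,X_n)$ as a martingale for $(\mathcal F_k\otimes\mathcal M)_{0\le k\le n}$. Take a decomposition $dx_k=b_k+c_k$ from (K). In this filtration, $\varepsilon_k\otimes b_k$ are martingale differences with conditional square function $(\sum|b_k|^2)^{1/2}$, and likewise for $c_k^*$. Approximate $b_k,c_k$ in $L_p$ by elements of $L_p\cap L_2$ and put the errors in the diagonal part. The $h_p$ norm of this martingale is then $\lesssim U$. Consequently $\|X\|_{\Lambda_p}\lesssim U$.

Next view $X$ as a martingale for $(\mathcal F_n\otimes\mathcal M_k)_{1\le k\le n}$. Its $h_p$ norm in this filtration is $\lesssim\|X\|_{\Lambda_p}\lesssim U$. Evaluating any decomposition at a fixed choice of signs gives a decomposition of a sign change of $x$. Each such decomposition costs at least $\|x\|_{h_p}$. Averaging over the signs and using Jensen's inequality gives $\|x\|_{h_p}\lesssim U$. This proves Theorem A. $\square$

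*Proof of the Corollary.* Parts 1 and 3 follow from Theorem A and (2).

For part 2, apply Theorem A to blocks of consecutive differences. This shows that convergence in $\mathcal H_1$ is equivalent to unconditional convergence in $L_1$.

If these conditions hold, the $\Lambda_1$ quasi-norms of the initial segments are bounded. Apply Theorem B to their real and imaginary parts and let $n\to\infty$. The projections $\bigwedge_nq_n(2^l)$ show that $\|x\|_{\Lambda_1}<\infty$.

Conversely, if $\|x\|_{\Lambda_1}<\infty$, all signed partial sums are bounded in $L_1$. The predual of a von Neumann algebra is weakly sequentially complete, so it contains no copy of $c_0$. The Bessaga–Pełczyński theorem gives unconditional convergence. $\square$

## 7. Proof of Theorem C

Since $E$ is contractive, $\|u\|_p\approx\|Eu\|_p+\|u-Eu\|_p$. Since $\pi_k$ preserves the expectation onto $\mathcal N$, we may assume $Ex_k=0$.

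### The tracial case

Suppose both states are traces. We prove the Rosenthal inequality
$$\mathbb E\Big\|\sum\varepsilon_kx_k\Big\|_p\approx\inf\left\{\Big(\sum\|a_k\|_p^p\Big)^{1/p}+\Big\|\Big(\sum E|b_k|^2\Big)^{1/2}\Big\|_p+\Big\|\Big(\sum E|c_k^*|^2\Big)^{1/2}\Big\|_p\right\}.\tag{10}$$
The infimum is over $x_k=a_k+b_k+c_k$, with centered $a_k\in L_p(\mathcal A_k)$ and centered $b_k,c_k\in L_2(\mathcal A_k)$. It is unchanged by the $\pi_k$, so (10) gives the first assertion of Theorem C.

Let $F_k$ be the expectation onto $\langle\mathcal N,\mathcal A_i:i<k\rangle$. Increasing independence says that $F_k=E$ on $\mathcal A_k$. Thus $0,x_1,\dots,x_n$ are martingale differences, and their $h_p$ norm is at most the infimum in (10). By Theorem A, it suffices to prove the reverse inequality.

Take any $h_p$ decomposition and apply to its terms the expectations $P_k$ onto $\mathcal A_k$. The resulting terms are centered, and the diagonal norm does not increase. For the column part $(b_k)$ and $\eta>0$, put
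$$\beta_k=P_kb_k,\quad\sigma^2=\sum E|\beta_k|^2,\quad\rho^2=\sum F_k|b_k|^2,\quad w_k=\beta_k(\sigma+\eta)^{p-2}.$$
Since $w_k\in L_2(\mathcal A_k)$,
$$\omega:=\Big(\sum F_k|w_k|^2\Big)^{1/2}=\sigma(\sigma+\eta)^{p-2}\le\sigma^{p-1}.$$
Complete positivity of the $F_k$ gives $\sum F_k(w_k^*b_k)=\omega u\rho$ for a contraction $u$. By Hölder's inequality,
$$\tau\big(\sigma^2(\sigma+\eta)^{p-2}\big)=\sum\tau(w_k^*b_k)\le\|\sigma\|_p^{p-1}\|\rho\|_p .$$
Letting $\eta\to0$ gives $\|\sigma\|_p\le\|\rho\|_p$. The row part is symmetric, so (10) follows.

### General states

We use Haagerup's reduction [HJX, §§2–4] in the following form. Let $G$ be the discrete group of dyadic rationals, acting by the modular group. For an invariant subalgebra $\mathcal B$, write $\widehat{\mathcal B}=\mathcal B\rtimes G$. Then $L_p(\mathcal A)\subset L_p(\widehat{\mathcal A})$ isometrically.

There are normal faithful states $\varphi_m=\widehat\varphi(d_m\,\cdot)$, with $d_m$ in the group von Neumann algebra of $G$ and independent of $\mathcal A$. The expectations $\Phi_m$ onto their centralizers $\mathcal R_m$ converge pointwise to the identity on $L_p(\widehat{\mathcal A})$. The canonical expectation onto each $\widehat{\mathcal B}$ preserves $\varphi_m$ and commutes with $\Phi_m$.

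The $\widehat{\mathcal A}_k$ are increasingly independent over $\widehat{\mathcal N}$. Indeed, let $(u_g)$ be the implementing unitaries. For $b\in\mathcal A_k$ and $a\in\langle\mathcal A_i:i<k\rangle$,
$$\widehat E(au_g\,bu_h)=E\big(a\,\sigma_g^\varphi(b)\big)u_{g+h}=\widehat E(au_g)\,\widehat E(bu_h).$$
Hence the algebras $\widehat{\mathcal A}_k\cap\mathcal R_m$ form a tracial increasingly independent system over $\widehat{\mathcal N}\cap\mathcal R_m$. The same holds for the second system.

Each $\pi_k$ extends to the crossed products by fixing the $u_g$. The extension preserves $\varphi_m$ and intertwines the expectations $\Phi_m$. Apply the tracial case to $\Phi_mx_k$ and let $m\to\infty$.

### Removing the signs

For an independent system, the expectation onto $\langle\mathcal N,\mathcal A_i:i\in I\rangle$ sends $\sum_kx_k$ to $\sum_{i\in I}x_i$. Thus every signed sum has norm within a factor $2$ of $\|\sum x_k\|_p$. This proves the second assertion. $\square$
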